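\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{qtn}[thm]{Question}
\newtheorem{step}{Step}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
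\newcommand{\N}{\mathcal{N}}
\newcommand{\cone}{\mathcal{C}}
\newcommand{\J}{\mathsf{J}}

\title[The light spectrum and Cardy's bound]{Discreteness of the light spectrum implies Cardy's bound in two-dimensional conformal field theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every chiral conformal net is now known to satisfy the trace class condition. Two-dimensional conformal nets need not satisfy it. We show that a failure is always visible at low energy. Suppose a two-dimensional conformal net with central charges $c_L,c_R$ has finitely many states of energy at most $E_0$, for some $E_0>(c_L+c_R)/24$. Then its entire spectrum is discrete, its partition function is bounded at all temperatures by a constant times Cardy's asymptotic expression, and it has the split property. We assume no modular invariance, rationality, or growth condition. The main step brings a state of arbitrary energy down to the threshold by passing to its modulus in a noncommutative $L^2$ space.
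\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Description of the main theorem and motivation}

A two-dimensional conformal field theory (CFT) is usually called \emph{compact} if its conformal Hamiltonian $H=L_0^L+L_0^R$ has discrete spectrum. Arguments about compact CFTs routinely use more than this, namely that the partition function converges. We consider three questions about a two-dimensional conformal net with central charges $c_L,c_R$.

\begin{qtn}\label{q:trace}
If $H$ has discrete spectrum, is $e^{-\beta H}$ trace class for every $\beta>0$?
\end{qtn}

\begin{qtn}\label{q:cardy}
If so, do the central charges limit the growth of $\Tr e^{-\beta H}$ as $\beta\to0$, in the way predicted by Cardy's formula?
\end{qtn}

\begin{qtn}\label{q:light}
Can the spectrum be discrete up to a very high energy and fail to be discrete beyond it?
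\end{qtn}

These questions form the non-chiral case of the trace class problem. For chiral nets, Morinelli, Tanimoto, and Weiner proved that the split property is automatic, and conjectured the same for the trace class condition \cite[Section~7]{MTW}. Henriques and Tener recently proved this conjecture \cite[Theorem~B]{HT}. Both proofs average over rotations and use that $L_0$ has integer spectrum (see \cite[Appendix~A]{Xu} for an account of this step in \cite{HT}). Integrality is lost in two dimensions, and so is the conclusion: \cite[Section~6]{MTW} constructs a two-dimensional net which is not split and whose spectrum accumulates at $0$. Some hypothesis is therefore necessary, and discreteness is the natural candidate. We know of no earlier result that derives from it any bound on the growth of the spectrum.

In physics, Question~\ref{q:cardy} is answered using modular invariance \cite{Cardy}. The same tool shows that the states of energy above $(c_L+c_R)/24$ are controlled by the \emph{light} states below it \cite{HKS}. These arguments presuppose a convergent partition function. Moreover, modular invariance is not among the axioms of a conformal net, and it fails for many nets.

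Theorem~\ref{thm:main} answers Questions~\ref{q:trace} and \ref{q:cardy} positively. It answers Question~\ref{q:light} negatively, with the threshold $(c_L+c_R)/24$.

The strategy comes from Adve's converse theorem for hyperbolic surface spectra \cite{Adve}. There, a unitary representation of $\mathrm{PSL}_2(\R)$ with discrete spectrum and an equivariant multiplication is shown to come from a compact orbifold, so that Weyl's law is a conclusion and not a hypothesis. The analytic core \cite[Sections~15.2 and 16.3]{Adve} is a descent. Positivity controls an eigenvector through the low energy part of its square. Iterating leads to a bounded range of energies, where discreteness makes all norms equivalent, and this eventually yields $L^\infty$ bounds at every energy. We carry out such a descent in a CFT. The state space is the noncommutative $L^2$ space of a local algebra, and the square is replaced by the modulus. A single step then takes us from any energy to the threshold.

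\subsection{Conformal systems and the main theorem}

The proof involves only one local algebra, so we isolate the properties that it uses.

Let $\D$ be the universal cover of $\Diff_+(S^1)$, realized as the group of increasing diffeomorphisms of $\R$ commuting with translation by $2\pi$. Fix $n\geq1$. Let $U$ be a projective unitary positive energy representation of $\D^n$ on a Hilbert space $\HH$, with central charges $c_1,\dots,c_n>0$ and stress tensors $T_1,\dots,T_n$ (see Subsection~\ref{subsec:stress}). Put
\[
L_0^\sigma=T_\sigma(1),\qquad H=\sum_{\sigma=1}^n L_0^\sigma,\qquad c=\sum_{\sigma=1}^n c_\sigma,\qquad J=(-\tfrac\pi2,\tfrac\pi2).
\]
The \emph{M\"obius subgroup} of $\D^n$ is generated by the vector fields $1,\cos\theta,\sin\theta$ in each factor.

\begin{defn}[Conformal system]\label{def:system}
A \emph{conformal system} consists of $U$ as above, a von Neumann algebra $M$ on $\HH$, and a M\"obius invariant unit vector $\Omega$ that is cyclic and separating for $M$, with the following properties.
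\begin{itemize}
\item \emph{Local action}: If $\gamma\in\D^n$ and each $\gamma_\sigma$ is the identity on $J$, then $U(\gamma)\in M'$.
\item \emph{Isotony}: If $\gamma$ is in the M\"obius subgroup and $\gamma_\sigma(J)\subseteq J$ for each $\sigma$, then $U(\gamma)MU(\gamma)^*\subseteq M$.
\item \emph{Bisognano--Wichmann property}: The modular operator $\Delta$ of $(M,\Omega)$ satisfies
\[
\log\Delta=\sum_\sigma T_\sigma(-2\pi\cos\theta).
\]
\end{itemize}
\end{defn}

\begin{exmp}\label{ex:net}
Let $\A$ be a \emph{two-dimensional conformal net}, by which we mean an irreducible, local, diffeomorphism covariant net on two-dimensional Minkowski space with a unique vacuum \cite[Section~2]{KL}. Take $n=2$, one factor of $\D$ for each null coordinate $\tan(\theta/2)$, and let $M$ be the algebra of the double cone $J\times J$. The first two properties are among the axioms of $\A$. The Reeh--Schlieder and Bisognano--Wichmann properties are standard consequences of the axioms \cite{BGL,KL}. Thus $\A$ gives a conformal system.
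\end{exmp}

Definition~\ref{def:system} does not mention commutativity at spacelike separation. Hence it also covers fermionic and non-local nets with the Bisognano--Wichmann property.

\begin{thm}[Cardy's bound from the light spectrum]\label{thm:main}
Let $(M,\Omega,U)$ be a conformal system. Suppose that the spectral projection $1_{[0,E_0]}(H)$ has finite rank for some $E_0>c/24$. Then $H$ has discrete spectrum, and there is a constant $C$ such that
\begin{equation}\label{eq:main}
\Tr\exp\Big(-\sum_\sigma\beta_\sigma L_0^\sigma\Big)\leq C\exp\Big(\sum_\sigma\frac{\pi^2c_\sigma}{6\beta_\sigma}\Big)\qquad\text{for all }\beta_1,\dots,\beta_n>0.
\end{equation}
\end{thm}

\begin{cor}\label{cor:net}
For a two-dimensional conformal net $\A$, the following are equivalent.
\begin{enumerate}
\item[(i)] The essential spectrum of $H$ does not meet $[0,(c_L+c_R)/24]$.
\item[(ii)] $H$ has discrete spectrum.
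\item[(iii)] $e^{-\beta H}$ is trace class for every $\beta>0$.
\item[(iv)] There is a constant $C$ such that for all $h_L,h_R\geq0$, the number of states with $L_0^L\leq h_L$ and $L_0^R\leq h_R$ is at most
\[
C\exp\Big(2\pi\sqrt{c_Lh_L/6}+2\pi\sqrt{c_Rh_R/6}\Big).
\]
\end{enumerate}
When these conditions hold, $\A$ has the split property.
\end{cor}

\begin{proof}
The essential spectrum is closed, so (i) is the hypothesis of Theorem~\ref{thm:main}. By \eqref{eq:main}, the number of states in (iv) is at most $C\exp\sum_\sigma(\beta_\sigma h_\sigma+\pi^2c_\sigma/6\beta_\sigma)$, and taking the infimum over $\beta$ gives (iv). The implications (iv) $\Rightarrow$ (iii) $\Rightarrow$ (ii) $\Rightarrow$ (i) are clear.

Let $O,\tilde O$ be double cones with the closure of $O$ contained in $\tilde O$. After a M\"obius transformation and an enlargement of $O$, we have $\tilde O=J\times J$ and $O=J_0\times J_0$ with $J_0$ a smaller interval symmetric about $0$. Both modular groups then lie in the diagonal M\"obius group, whose rotations are generated by $H$. By \cite[Proposition~3.1]{BDL}, the trace norm of $\Delta_{\tilde O}^{1/4}\Delta_O^{-1/4}$ equals $\Tr e^{-\ell H}$ for some $\ell>0$, so it is finite. For an inclusion of factors, such finiteness implies that the inclusion is split \cite[Section~5.1]{BDL}.
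\end{proof}

\subsection{Technical remarks}

\begin{rem}[Sharpness of the bound]
Only the constant in \eqref{eq:main} can be improved. For the tensor product of a left-moving and a right-moving $E_8$ lattice net, the trace is asymptotic to the exponential on the right hand side as $\beta_L,\beta_R\to0$. There is no matching lower bound in general, as products of Virasoro nets with large central charge show.
\end{rem}

\begin{rem}[The threshold]
We do not prove that $c/24$ is the optimal threshold. Physical examples suggest that it is close to optimal. The continuum of Liouville theory begins at $(c_L+c_R-2)/24$, and the singular CFTs of \cite{SW} are expected to have a vacuum, then a gap, and then a continuum of Liouville type. In particular, we do not expect an arbitrary gap above the vacuum to suffice.
\end{rem}

\begin{rem}[Use of discreteness]
The finite rank hypothesis enters once, in Section~\ref{sec:Linfty}, where a basis of light states is approximated by vectors in $M'\Omega$. The constant $C$ depends on the norms of the operators used there. We do not bound it in terms of the light spectrum alone.
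\end{rem}

\subsection{Organization}

Sections~\ref{sec:diff} and \ref{sec:standard} contain preliminaries on diffeomorphisms and on standard forms. Section~\ref{sec:outline} outlines the proof and states the two intermediate theorems. The proof is then given as a chain of reductions:
\[
\emptyset\xrightarrow{\text{Section~\ref{sec:energy}}}\text{Theorem~\ref{thm:energy}}\xrightarrow{\text{Section~\ref{sec:Linfty}}}\text{Theorem~\ref{thm:Linfty}}\xrightarrow{\text{Section~\ref{sec:cardy}}}\text{Theorem~\ref{thm:main}}.
\]

\subsection{Notation and conventions}

We write $X\lesssim Y$ or $X=O(Y)$ when $|X|$ is at most a constant times $Y$. Constants may depend on the conformal system, on $E_0$, and on any parameters shown as subscripts. Inner products are linear in the second argument. Vector fields on the circle are identified with smooth real $2\pi$-periodic functions $f=\sum_m\hat f_me^{im\theta}$, and $\gamma^*f=(f\circ\gamma)/\gamma'$. Three vector fields appear throughout:
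\[
f_+=\tfrac12(1-\sin\theta),\qquad f_-=\tfrac12(1+\sin\theta),\qquad f_0=-2\pi\cos\theta.
\]

\section{Preliminaries on $\Diff_+(S^1)$}\label{sec:diff}

\subsection{The stress tensor}\label{subsec:stress}

We use the following standard description of positive energy representations. See \cite{GW,TL,CW,FH} for lowest weight representations, and \cite[Appendix~A]{Carpi} and \cite{NS,Zellner} for the reduction to that case.

On $\HH^\infty=\bigcap_k\Dom(H^k)$ there are $n$ commuting unitary representations $L_m^\sigma$ of the Virasoro algebra. In particular, $L_{-m}^\sigma$ is the formal adjoint of $L_m^\sigma$, and
\begin{equation}\label{eq:vir}
[L_m^\sigma,L_{-m}^\sigma]=2mL_0^\sigma+\tfrac{c_\sigma}{12}(m^3-m).
\end{equation}
The operators $L_0^\sigma$ are positive and commute strongly, and $L_m^\sigma$ shifts the spectral subspaces of $L_0^\sigma$ by $-m$. The stress tensor $T_\sigma(f)=\sum_m\hat f_mL_m^\sigma$ satisfies
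\begin{equation}\label{eq:linear}
\|T_\sigma(f)v\|\lesssim_f\|(1+H)v\|.
\end{equation}
Sums $\sum_\sigma T_\sigma(f_\sigma)$ are essentially self-adjoint on $\HH^\infty$ and generate, up to phases, the images under $U$ of the corresponding flows. We use the same symbol for their closures. The operators
\[
P_\pm=\sum_\sigma T_\sigma(f_\pm)
\]
generate parabolic M\"obius subgroups and are positive. Finally, $U(\gamma)$ preserves $\HH^\infty$, and on this space
\begin{equation}\label{eq:transform}
U(\gamma)^*T_\sigma(f)U(\gamma)=T_\sigma(\gamma_\sigma^*f)+c_\sigma\,a(\gamma_\sigma,f).
\end{equation}
Here, for $\gamma\in\D$ with Schwarzian derivative $S\gamma$,
\[
a(\gamma,f)=\frac1{24\pi}\int_0^{2\pi}\Big(S\gamma+\frac{\gamma'^2-1}{2}\Big)\,\gamma^*f\,d\theta.
\]

\subsection{The anomaly of a M\"obius vector field}

If $f$ is a nonzero linear combination of $1,\cos\theta,\sin\theta$, then $I=f'^2-2ff''-f^2$ is a constant. It equals $0$ for $f_\pm$ and $4\pi^2$ for $f_0$. Let $F=\gamma^*f$. The chain rule gives
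\[
F'^2-2FF''=(f'^2-2ff'')\circ\gamma+2F^2S\gamma.
\]
Since $f\circ\gamma=F\gamma'$, this can be rewritten as
\begin{equation}\label{eq:casimir}
F'^2-2FF''-F^2=I+2F^2\Big(S\gamma+\frac{\gamma'^2-1}2\Big).
\end{equation}
Dividing by $F$ and integrating,
\begin{equation}\label{eq:W}
a(\gamma,f)=\frac{W(F)}{48\pi},\qquad\text{where}\qquad W(F)=\int_0^{2\pi}\Big(\frac{F'^2-I}{F}-F\Big)d\theta.
\end{equation}
By \eqref{eq:casimir}, the integrand is smooth at the zeros of $F$.

\subsection{Diffeomorphisms with prescribed pullback}

For $0<\delta\leq\frac12$, set $b=\pi/2\delta$ and
\[
\D_\delta=\{\gamma\in\D:\gamma(\theta)=b\theta\text{ for }|\theta|\leq\delta\}.
\]
Elements of $\D_\delta$ stretch $(-\delta,\delta)$ linearly onto $J$. For $\delta=(\delta_1,\dots,\delta_n)$ we write $\D_\delta=\prod_\sigma\D_{\delta_\sigma}$.

Let $f$ be $f_+$ or $f_0$. Both vanish at $\pi/2$ and are positive on $(\pi/2,3\pi/2)$. Call a vector field $F$ \emph{admissible} if it is positive on $(\delta,2\pi-\delta)$ and equals $b^{-1}f(b\theta)$ on a neighborhood of $[-\delta,\delta]$. For such $F$, the integral $W(F)$ makes sense, and
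\[
\tau(F)=\int_{\delta+x}^{2\pi-\delta-x}\frac{d\theta}{F}-\int_{\pi/2+bx}^{3\pi/2-bx}\frac{d\theta}{f}
\]
is independent of $x$ for small $x>0$. The number $\tau(F)$ is the obstruction to writing $F=\gamma^*f$ with $\gamma\in\D_\delta$. The next lemma computes the cost of removing it.

\begin{lem}\label{lem:prescribe}
Let $F$ be admissible. There are $\gamma_j\in\D_\delta$ such that $F_j=\gamma_j^*f$ converges uniformly to $F$ and
\[
a(\gamma_j,f)\longrightarrow\frac{W(F)+2I\tau(F)}{48\pi}.
\]
If $f=f_0$, then $F_j\to F$ in the Sobolev space $H^{3/2}(S^1)$ as well.
\end{lem}

\begin{proof}
Suppose first that $\tau(F)=0$. Solve $\gamma'=(f\circ\gamma)/F$ on $[\delta+x,2\pi-\delta-x]$ with $\gamma(\delta+x)=\pi/2+bx$. Vanishing of $\tau(F)$ says that the solution ends at $3\pi/2-bx$. Near the two ends it agrees with $b\theta$ and with $2\pi+b(\theta-2\pi)$ respectively, by uniqueness of solutions. Hence it extends to $\gamma\in\D_\delta$ with $\gamma^*f=F$.

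In general, let $u$ be a coordinate on $(\delta,2\pi-\delta)$ with $du=d\theta/F$. Then $u\to-\infty$ as $\theta\downarrow\delta$. Fix $\chi\in C_c^\infty(-2,-1)$ with integral $1$. For large $j$, define
\[
\mu(u)=\frac{\tau(F)}{j}\chi\Big(\frac uj\Big),\qquad G=\frac1{1-\mu},\qquad F_j=FG,
\]
with $G=1$ on $[-\delta,\delta]$. Then $F_j$ is admissible and $\tau(F_j)=\tau(F)-\int\mu\,du=0$. Thus $F_j=\gamma_j^*f$ for some $\gamma_j\in\D_\delta$. In the rest of the proof, constants may depend on $F$. The function $G-1$ is supported in a $u$-interval of length $j$, and
\begin{equation}\label{eq:G}
G-1=O(j^{-1}),\qquad G_u=O(j^{-2}),\qquad G_{uu}=O(j^{-3}).
\end{equation}
In particular, $F_j\to F$ uniformly.

We have $F_j'=F'G+G_u$. Substituting this in \eqref{eq:W}, and integrating the term $2F'G_u$ by parts in $u$, gives
\[
W(F_j)-W(F)=\int\Big[(G-1)(F'^2-2FF''-F^2)-I\Big(\frac1G-1\Big)+\frac{G_u^2}{G}\Big]du.
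\]
On the support of $G-1$ we have $F=b^{-1}f(b\theta)$, so there $F'^2-2FF''-F^2=I+(b^2-1)F^2$ by \eqref{eq:casimir}. Therefore
\[
W(F_j)-W(F)=\int\Big[I\Big(G-\frac1G\Big)+(b^2-1)F^2(G-1)+\frac{G_u^2}{G}\Big]du.
\]
Now $G-1/G=2\mu+O(\mu^2)$, and $\int F^2\,du=\int_\delta^{2\pi-\delta}F\,d\theta$ is finite. By \eqref{eq:G}, the right hand side tends to $2I\tau(F)$.

Finally, let $f=f_0$ and write $x=\theta-\delta$. Every smooth real function $\varphi$ on the circle supported in $0<x<1$ satisfies
\begin{equation}\label{eq:trace}
\sum_m|m||\hat\varphi_m|^2\lesssim\int\Big(\frac{\varphi^2}{x}+x\varphi'^2\Big)d\theta.
\end{equation}
Indeed, the left hand side is a constant times the Dirichlet energy of the harmonic extension of $\varphi$ to the half-cylinder $S^1\times(0,\infty)$. The right hand side is a constant times the energy of the competing extension $\varphi(\delta+r)\max(\cos\alpha,0)$, where $(r,\alpha)$ are polar coordinates at the boundary point $\delta$.

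Apply \eqref{eq:trace} to $\varphi=(F_j-F)'$. We have
\[
\varphi=F'(G-1)+G_u,\qquad\varphi'=F''(G-1)+\frac{F'G_u+G_{uu}}{F}.
\]
Since $F$ has a simple zero at $\delta$, the measure $d\theta/x$ is comparable to $du$ on the support of $\varphi$. By \eqref{eq:G}, the right hand side of \eqref{eq:trace} is $O(j^{-1})$. Hence $F_j\to F$ in $H^{3/2}$.
\end{proof}

\section{Preliminaries on standard forms}\label{sec:standard}

\subsection{The modulus of a vector}

Let $\N$ be a von Neumann algebra on a Hilbert space $\K$, with a cyclic and separating vector $\Xi$, modular operator $\Delta_\Xi$, and modular conjugation $\J$. The \emph{natural cone} $\cone$ is the closure of $\Delta_\Xi^{1/4}\N_+\Xi$. We need the following facts from \cite{Araki,Haagerup}.

\begin{itemize}
\item The inner product of two vectors in $\cone$ is nonnegative.
\item For each $w\in\K$ there is a unique $|w|\in\cone$, the \emph{modulus} of $w$, that defines the same vector functional on $\N$ as $w$. There is a partial isometry $u\in\N'$ with $u|w|=w$ and $u^*w=|w|$.
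\item If $\J\zeta=\zeta$, then $\zeta=\zeta_+-\zeta_-$ for some $\zeta_\pm\in\cone$ with $\N\zeta_+\perp\N\zeta_-$. Consequently $|\zeta|=\zeta_++\zeta_-$.
\end{itemize}

For $\N=L^\infty(X)$ acting on $L^2(X)$ and $\Xi=1$, the modulus is the pointwise absolute value.

\subsection{A Kato inequality}

Taking absolute values does not increase a Dirichlet integral. The proposition below is the version of this fact that we need. Its ingredients are known. The identity \eqref{eq:borchers} is used in \cite[Section~3.2]{BDL}, and the remainder is the Beurling--Deny argument for standard forms, as in \cite{Cipriani}.

\begin{prop}\label{prop:kato}
Let $P\geq0$ be self-adjoint with $P\Xi=0$. Suppose that $e^{isP}\N e^{-isP}\subseteq\N$ for all $s\geq0$, or for all $s\leq0$. If $w\in\Dom(P^{1/2})$, then $|w|\in\Dom(P^{1/2})$ and
\[
\big\|P^{1/2}|w|\big\|^2\leq2\|P^{1/2}w\|^2.
\]
\end{prop}

\begin{proof}
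Let the sign $\pm$ be such that $e^{\pm isP}$ conjugates $\N$ into itself for $s\geq0$. Borchers' theorem \cite{Borchers} states that
\[
\Delta_\Xi^{it}P\Delta_\Xi^{-it}=e^{\mp2\pi t}P\qquad\text{and}\qquad\J P\J=P.
\]
So for $x\in\N$ and $s\geq0$,
\[
\Delta_\Xi^{it}\big(e^{\pm isP}xe^{\mp isP}\big)\Xi=\exp(\pm ie^{\mp2\pi t}sP)\,\Delta_\Xi^{it}x\Xi.
\]
Both sides extend continuously to the strip $-\frac12\leq\im t\leq0$, holomorphically in its interior. At $t=-i/4$ we obtain
\begin{equation}\label{eq:borchers}
\Delta_\Xi^{1/4}\big(e^{\pm isP}xe^{\mp isP}\big)\Xi=e^{-sP}\Delta_\Xi^{1/4}x\Xi.
\end{equation}
Thus $e^{-sP}$ preserves $\cone$.

The same reasoning applies to $M_2(\N)$ acting by left multiplication on $2\times2$ matrices over $\K$, with the vector $\mathrm{diag}(\Xi,\Xi)$ and with $P$ acting on each entry. The modular conjugation is now $(w_{ij})\mapsto(\J w_{ji})$. It fixes the first of the two vectors
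\[
\zeta=\begin{pmatrix}0&w\\\J w&0\end{pmatrix},\qquad\begin{pmatrix}|w|&0\\0&|\J w|\end{pmatrix}.
\]
The second vector lies in the natural cone and defines the same functional on $M_2(\N)$ as $\zeta$, so it equals $|\zeta|$. Since $e^{-sP}$ preserves the cone,
\[
\langle|\zeta|,e^{-sP}|\zeta|\rangle-\langle\zeta,e^{-sP}\zeta\rangle=4\langle\zeta_+,e^{-sP}\zeta_-\rangle\geq0.
\]
The vectors $\zeta$ and $|\zeta|$ have equal norms, so
\[
\langle|w|,(1-e^{-sP})|w|\rangle\leq\langle|\zeta|,(1-e^{-sP})|\zeta|\rangle\leq\langle\zeta,(1-e^{-sP})\zeta\rangle=2\langle w,(1-e^{-sP})w\rangle.
\]
Divide by $s$ and let $s\downarrow0$, using monotone convergence.
\end{proof}

\section{Outline of the proof}\label{sec:outline}

From now on, fix a conformal system $(M,\Omega,U)$. To count states we must treat many of them at once.

\begin{defn}[Ensemble]
Let $\Lambda=(\Lambda_1,\dots,\Lambda_n)$ with $\Lambda_\sigma\geq1$. An \emph{ensemble of size $\Lambda$} is an orthonormal family $v_1,\dots,v_N\in\HH$, together with weights $q_1,\dots,q_N>0$ of sum $1$, such that for every $i$ and $\sigma$ the spectral measure of $L_0^\sigma$ in $v_i$ is concentrated on a set of the form $[h,h+1)\cap[0,\Lambda_\sigma]$.
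\end{defn}

The $v_i$ need not be eigenvectors, because the spectrum is not yet known to be discrete. They do lie in $\HH^\infty$. Moreover $\langle v_i,L_m^\sigma v_i\rangle=0$ for $m\neq0$, so
\begin{equation}\label{eq:mean}
\langle v_i,T_\sigma(F)v_i\rangle=\hat F_0\,\langle v_i,L_0^\sigma v_i\rangle.
\end{equation}

Given an ensemble, let $e_1,\dots,e_N$ be the standard basis of $\C^N$, and put
\[
\K=\HH\otimes\C^N\otimes\C^N,\qquad\N=M\otimes M_N(\C)\otimes1,\qquad\Xi=\Omega\otimes\Theta,\qquad\Theta=\sum_i\sqrt{q_i}\,e_i\otimes e_i.
\]
Then $\Xi$ is cyclic and separating for $\N$, and $\N'=M'\otimes1\otimes M_N(\C)$. Operators on $\HH$ act on the first factor of $\K$. For $\gamma\in\D^n$, define the unit vector
\[
\Psi_\gamma=\sum_i\sqrt{q_i}\;U(\gamma)v_i\otimes e_i\otimes e_1.
\]
If $\gamma,\tilde\gamma\in\D_\delta$, then each component of $\tilde\gamma\gamma^{-1}$ is the identity on $J$, so $U(\tilde\gamma\gamma^{-1})\in M'$. Hence
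\begin{equation}\label{eq:xi}
\xi=|\Psi_\gamma|\quad\text{is the same for all }\gamma\in\D_\delta.
\end{equation}
The vector $\xi$ records what the ensemble looks like in a small region, magnified to the size of $J$. The proof has three steps.

\begin{step}
Show that $\xi$ has energy at most slightly more than $c/24$, however large the energy of the ensemble is.
\end{step}

\begin{thm}[Energy bound]\label{thm:energy}
Let $0<\eta\leq\frac12$. For every ensemble of size $\Lambda$ and every $\delta$ with $0<\delta_\sigma\leq\eta/\sqrt{\Lambda_\sigma}$, the vector \eqref{eq:xi} satisfies
\[
\|H^{1/2}\xi\|^2\leq\frac c{24}+4(c+n)\eta.
\]
\end{thm}

This holds with no assumption on the spectrum. The point is that $H=P_++P_-$, and that Proposition~\ref{prop:kato} can be applied to the two summands with two different choices of $\gamma$. Minimizing a null energy over all states with a given restriction to a local algebra is an idea of Wall \cite{Wall}, developed by Ceyhan and Faulkner \cite{CF}. Using diffeomorphisms for such a minimization goes back to the quantum energy inequalities of \cite{Flanagan,FH}.

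\begin{step}
Use finite-dimensionality of the light states to show that every ensemble has a definite overlap with vectors created from the vacuum by bounded operators.
\end{step}

\begin{thm}[$L^\infty$ bound]\label{thm:Linfty}
Assume the hypothesis of Theorem~\ref{thm:main}. There are constants $\eta\in(0,\frac12]$ and $\kappa>0$ with the following property. For every ensemble of size $\Lambda$, every $\delta$ with $0<\delta_\sigma\leq\eta/\sqrt{\Lambda_\sigma}$, and every $\gamma\in\D_\delta$, there are $s_1,\dots,s_N\in M'$ such that
\begin{equation}\label{eq:Linfty}
\sum_is_is_i^*\leq1\qquad\text{and}\qquad\Big|\sum_iq_i\langle U(\gamma)v_i,s_i\Omega\rangle\Big|\geq\kappa.
\end{equation}
\end{thm}

It is essential that $\kappa$ does not depend on $N$ or $\Lambda$. The passage from $\xi$ back to $\Psi_\gamma$ is the argument behind Uhlmann's theorem on transition probabilities \cite{Uhlmann}.

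\begin{step}
Deduce a bound on the number of states. On a compact manifold, one obtains the upper bound in Weyl's law from a sup norm bound on a sum of squares of eigenfunctions. The first inequality in \eqref{eq:Linfty} plays that role here. The resulting count is a form of the Bekenstein bound (compare \cite{Casini,HW}). To get Cardy's constant, we choose $\gamma$ so that it turns the modular Hamiltonian into approximately $\sum_\sigma\beta_\sigma L_0^\sigma$ plus a scalar.
\end{step}

We present the steps in the order 3, 2, 1.

\section{$L^\infty$ bound $\Longrightarrow$ Cardy's bound}\label{sec:cardy}

In this section we prove Theorem~\ref{thm:main} assuming Theorem~\ref{thm:Linfty}. Fix $\eta,\kappa$ as in the latter.

\subsection{A counting inequality}

For $\gamma\in\D^n$, put $K_\gamma=U(\gamma)^*(\log\Delta)U(\gamma)$. By the Bisognano--Wichmann property and \eqref{eq:transform}, on $\HH^\infty$ we have
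\begin{equation}\label{eq:K}
K_\gamma=\sum_\sigma\big(T_\sigma(\gamma_\sigma^*f_0)+c_\sigma a(\gamma_\sigma,f_0)\big).
\end{equation}

\begin{lem}\label{lem:count}
Let the ensemble and $\gamma$ be as in Theorem~\ref{thm:Linfty}. Suppose $t_1,\dots,t_N\in\R$ and $V>0$ satisfy $\sum_iq_i\|(K_\gamma-t_i)v_i\|^2\leq V^2$. Then
\[
\sum_iq_i^2e^{t_i}\geq\frac{\kappa^2}{4}e^{-2V/\kappa}.
\]
\end{lem}

\begin{proof}
Take $s_i$ as in \eqref{eq:Linfty}. Let $R=2V/\kappa$, and let $Q_i$ be the spectral projection of $\log\Delta$ for $(-\infty,t_i+R]$. Since $\|s_i\|\leq1$, the inequalities of Chebyshev and Cauchy--Schwarz give
\[
\sum_iq_i|\langle(1-Q_i)U(\gamma)v_i,s_i\Omega\rangle|\leq\frac1R\sum_iq_i\|(K_\gamma-t_i)v_i\|\leq\frac\kappa2.
\]
The modular operator of $M'$ is $\Delta^{-1}$, so $\|\Delta^{-1/2}s_i\Omega\|=\|s_i^*\Omega\|$. It follows that
\[
\|Q_is_i\Omega\|\leq e^{(t_i+R)/2}\|s_i^*\Omega\|.
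\]
Also $\sum_i\|s_i^*\Omega\|^2\leq1$ by \eqref{eq:Linfty}. Therefore
\[
\frac\kappa2\leq\sum_iq_i\|Q_is_i\Omega\|\leq e^{R/2}\Big(\sum_iq_i^2e^{t_i}\Big)^{1/2}.\qedhere
\]
\end{proof}

\begin{prop}\label{prop:discrete}
$H$ has discrete spectrum.
\end{prop}

\begin{proof}
For $h\in\Z_{\geq0}^n$, let $\HH_h$ be the joint spectral subspace on which $L_0^\sigma\in[h_\sigma,h_\sigma+1)$ for all $\sigma$. It suffices to show that each $\HH_h$ is finite-dimensional. Put $\Lambda_\sigma=h_\sigma+1$ and $\delta_\sigma=\eta/\sqrt{\Lambda_\sigma}$, and fix any $\gamma\in\D_\delta$. By \eqref{eq:linear} and \eqref{eq:K}, there is $V>0$ with $\|K_\gamma v\|\leq V\|v\|$ for all $v\in\HH_h$. Any $N$ orthonormal vectors in $\HH_h$, with weights $1/N$, form an ensemble of size $\Lambda$. Lemma~\ref{lem:count} with $t_i=0$ gives $N\leq4\kappa^{-2}e^{2V/\kappa}$.
\end{proof}

\subsection{A thermal diffeomorphism}

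\begin{lem}\label{lem:thermal}
Let $0<\varepsilon\leq\frac12$ and $0<\beta\leq1$. There is $\gamma\in\D_{\varepsilon\beta}$ such that
\begin{equation}\label{eq:anomaly}
a(\gamma,f_0)=\frac{\pi^2}{6\beta}+O_\varepsilon(1),
\end{equation}
and such that $g=\gamma^*f_0-\beta$ satisfies
\begin{equation}\label{eq:g}
\beta^{-4}|\hat g_0|^2+\sum_m(\beta^{-3}+|m|^3)|\hat g_m|^2\lesssim_\varepsilon1.
\end{equation}
\end{lem}

\begin{proof}
Choose an even smooth function $\Phi$ on $\R$, depending only on $\varepsilon$, with
\[
\Phi(t)=-4\varepsilon\cos\frac{\pi t}{2\varepsilon}\ \text{ for }|t|\leq\frac{3\varepsilon}2,\qquad\Phi(t)>0\ \text{ for }|t|>\varepsilon,\qquad\Phi(t)=1\ \text{ for }|t|\geq2\varepsilon.
\]
Let $\delta=\varepsilon\beta$, and let $F$ be the periodic function equal to $\beta\Phi(\theta/\beta)$ on $[-\pi,\pi]$. Then $F$ is admissible for $f_0$.

Compute $\tau(F)$ with $x=\delta/4$. After the substitution $\theta=\beta t$, the contributions of $|\theta|\leq2\delta$ to the integrals of $1/F$ and $(F'^2-I)/F$ are independent of $\beta$. The second integral in the definition of $\tau(F)$ is an absolute constant. On the rest of the circle, $F=\beta$. Hence
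\[
\tau(F)=\frac{2\pi}\beta+O_\varepsilon(1),\qquad W(F)=-\frac{2\pi I}{\beta}+O_\varepsilon(1).
\]
Since $I=4\pi^2$, we obtain
\[
\frac{W(F)+2I\tau(F)}{48\pi}=\frac{\pi^2}{6\beta}+O_\varepsilon(1).
\]

Next, on $[-\pi,\pi]$ the function $g^\circ=F-\beta$ equals $\beta(\Phi-1)(\theta/\beta)$, where $\Phi-1$ has compact support. By scaling,
\[
\|g^\circ\|_{L^1}\lesssim_\varepsilon\beta^2,\qquad\|g^\circ\|_{L^2}^2\lesssim_\varepsilon\beta^3,\qquad\sum_m|m|^3|\hat g^\circ_m|^2\lesssim\|(g^\circ)'\|_{L^2}\|(g^\circ)''\|_{L^2}\lesssim_\varepsilon1.
\]
So $g^\circ$ satisfies \eqref{eq:g}. Now take $\gamma=\gamma_j$ from Lemma~\ref{lem:prescribe}, with $j$ sufficiently large in terms of $\varepsilon$ and $\beta$.
\end{proof}

\subsection{The partition function}

By Proposition~\ref{prop:discrete}, $\HH$ has an orthonormal basis of joint eigenvectors of the $L_0^\sigma$. Set $D=8(1+\pi^2c/6)$. For $\beta\in(0,1]^n$ and $h\in[0,\infty)^n$, define
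\[
w_\beta(h)=\prod_\sigma e^{-\beta_\sigma h_\sigma}\,1_{h_\sigma\leq D\beta_\sigma^{-2}},\qquad Z^\circ(\beta)=\Tr w_\beta(L_0),
\]
where $L_0=(L_0^1,\dots,L_0^n)$. This truncated partition function is a finite sum.

\begin{prop}\label{prop:truncated}
For all $\beta\in(0,1]^n$, we have $Z^\circ(\beta)\lesssim\exp\big(\sum_\sigma\pi^2c_\sigma/6\beta_\sigma\big)$.
\end{prop}

\begin{proof}
Let $v_1,\dots,v_N$ be the basis vectors whose joint eigenvalues $h_i$ satisfy $w_\beta(h_i)\neq0$. With the weights $q_i=w_\beta(h_i)/Z^\circ(\beta)$, they form an ensemble of size $\Lambda$, where $\Lambda_\sigma=D\beta_\sigma^{-2}$.

We first estimate $\alpha_m=\sum_iq_i\|L_m^\sigma v_i\|^2$ for a fixed $\sigma$. Clearly $\alpha_0\lesssim\beta_\sigma^{-4}$. Let $m\geq1$, and write $h+m$ for the result of adding $m$ to the coordinate $h_\sigma$. Then $w_\beta(h+m)\leq e^{-\beta_\sigma m}w_\beta(h)$. By cyclicity of the trace,
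\[
\Tr\big(L_{-m}^\sigma L_m^\sigma\,w_\beta(L_0)\big)=\Tr\big(L_m^\sigma L_{-m}^\sigma\,w_\beta(L_0+m)\big).
\]
Hence $\alpha_m\leq e^{-\beta_\sigma m}\alpha_{-m}$. On the other hand, \eqref{eq:vir} gives $\alpha_{-m}\leq\alpha_m+2m\Lambda_\sigma+c_\sigma m^3/12$. Combining the two inequalities, and using $(1-e^{-x})^{-1}\leq1+x^{-1}$,
\begin{equation}\label{eq:alpha}
\alpha_m\leq\alpha_{-m}\leq\Big(2m\Lambda_\sigma+\frac{c_\sigma m^3}{12}\Big)\Big(1+\frac1{\beta_\sigma m}\Big)\lesssim\beta_\sigma^{-3}+m^3.
\end{equation}

Put $\varepsilon=\eta/\sqrt D$, so that $\delta_\sigma=\varepsilon\beta_\sigma$ equals $\eta/\sqrt{\Lambda_\sigma}$. For each $\sigma$, let $\gamma_\sigma$ and $g_\sigma$ be given by Lemma~\ref{lem:thermal} with $\beta=\beta_\sigma$. Define
\[
a=\sum_\sigma c_\sigma a(\gamma_\sigma,f_0),\qquad t_i=a+\sum_\sigma\beta_\sigma h_{i,\sigma}.
\]
By \eqref{eq:K}, we have $(K_\gamma-t_i)v_i=\sum_\sigma T_\sigma(g_\sigma)v_i$. For fixed $i$ and $\sigma$, the vectors $L_m^\sigma v_i$ are mutually orthogonal. Thus \eqref{eq:g} and \eqref{eq:alpha} give
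\[
\sum_iq_i\|T_\sigma(g_\sigma)v_i\|^2=\sum_m|(\hat g_\sigma)_m|^2\alpha_m\lesssim1.
\]
So Lemma~\ref{lem:count} applies with a constant $V$ that does not depend on $\beta$, and yields
\[
1\lesssim\sum_iq_i^2e^{t_i}=\frac{e^a}{Z^\circ(\beta)}.
\]
The proposition now follows from \eqref{eq:anomaly}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:Linfty}]
Discreteness is Proposition~\ref{prop:discrete}. The left hand side of \eqref{eq:main} decreases in each $\beta_\sigma$. At the cost of multiplying $C$ by $e^{\pi^2c/6}$, we may therefore assume $\beta\in(0,1]^n$.

It remains to remove the truncation. To a joint eigenvalue $h$, attach $k\in\Z_{\geq0}^n$ by letting $k_\sigma$ be the least nonnegative integer with $h_\sigma\leq4^{k_\sigma}D\beta_\sigma^{-2}$. Put $\beta_\sigma^{(k)}=2^{-k_\sigma}\beta_\sigma$. Then $h$ survives the truncation in $Z^\circ(\beta^{(k)})$. If $k_\sigma\geq1$, then
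\[
(\beta_\sigma-\beta_\sigma^{(k)})h_\sigma\geq\frac{4^{k_\sigma}D}{8\beta_\sigma}\geq\frac{\pi^2c_\sigma}{6\beta_\sigma^{(k)}}+4^{k_\sigma}.
\]
Apply Proposition~\ref{prop:truncated} at $\beta^{(k)}$. It shows that the eigenvalues attached to $k$ contribute
\[
\lesssim\prod_{\sigma:\,k_\sigma=0}\exp\Big(\frac{\pi^2c_\sigma}{6\beta_\sigma}\Big)\prod_{\sigma:\,k_\sigma\geq1}\exp(-4^{k_\sigma})
\]
to the trace in \eqref{eq:main}. Summing over $k$ completes the proof.
\end{proof}

\section{Energy bound $\Longrightarrow$ $L^\infty$ bound}\label{sec:Linfty}

\begin{proof}[Proof of Theorem~\ref{thm:Linfty} assuming Theorem~\ref{thm:energy}]
We begin by fixing the constants. Choose $\eta\in(0,\frac12]$ so small that $E_1=c/24+4(c+n)\eta$ is less than $E_0$, and put $\vartheta=1-E_1/E_0$. Let $\Pi=1_{[0,E_0]}(H)$, and let $u_1,\dots,u_r$ be an orthonormal basis of $\Pi\HH$. Since $\Omega$ is cyclic for $M'$, there are $y_1,\dots,y_r\in M'$ with
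\[
\|y_k\Omega-u_k\|\leq\frac\vartheta{2r}.
\]
Set $B=\sum_k\|y_k\|$ and $\kappa=\vartheta/2B$.

Now let the ensemble, $\delta$, and $\gamma$ be as in the theorem, and let $\xi=|\Psi_\gamma|$. By Theorem~\ref{thm:energy} and Markov's inequality, $\|\Pi\xi\|^2\geq\vartheta$. Write
\[
\Pi\xi=\sum_ku_k\otimes m_k,\qquad m_k\in\C^N\otimes\C^N.
\]
The $v_i$ are orthonormal, so $\Psi_\gamma$ and $\Xi$ define the same state on $1\otimes M_N(\C)\otimes1$. The same is then true of $\xi$ and $\Xi$. Thus for every $X\in M_N(\C)$,
\[
\|(X\otimes1)m_k\|\leq\|(1\otimes X\otimes1)\xi\|=\|(X\otimes1)\Theta\|.
\]
Hence $(X\otimes1)\Theta\mapsto(X\otimes1)m_k$ is a contraction on $\C^N\otimes\C^N$ that commutes with $M_N(\C)\otimes1$. In other words, $m_k=(1\otimes z_k)\Theta$ for some $z_k\in M_N(\C)$ with $\|z_k\|\leq1$.

Let $y=\sum_ky_k\otimes1\otimes z_k$. Then $y\in\N'$ and $\|y\|\leq B$. Moreover,
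\[
\|y\Xi-\Pi\xi\|\leq\sum_k\|y_k\Omega-u_k\|\,\|m_k\|\leq\frac\vartheta2,
\]
so $\re\langle\xi,y\Xi\rangle\geq\vartheta/2$. Take a partial isometry $u\in\N'$ with $u^*\Psi_\gamma=\xi$, and put $x=uy/B$. This is a contraction in $\N'$ with
\[
|\langle\Psi_\gamma,x\Xi\rangle|=\frac{|\langle\xi,y\Xi\rangle|}{B}\geq\kappa.
\]

Finally, write $x=\sum_{j,i}x_{ji}\otimes1\otimes E_{ji}$, where $x_{ji}\in M'$ and the $E_{ji}$ are matrix units. Let $s_i=x_{1i}$. The $s_i$ form a row of a contraction, so $\sum_is_is_i^*\leq1$. Since
\[
x\Xi=\sum_{j,i}\sqrt{q_i}\;x_{ji}\Omega\otimes e_i\otimes e_j,
\]
we have $\langle\Psi_\gamma,x\Xi\rangle=\sum_iq_i\langle U(\gamma)v_i,s_i\Omega\rangle$. This proves \eqref{eq:Linfty}.
\end{proof}

\section{Proof of the energy bound}\label{sec:energy}

\subsection{Two diffeomorphisms}

The following lemma is the source of the threshold, which arises as $4\cdot\frac1{96}=\frac1{24}$.

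\begin{lem}\label{lem:parabolic}
Let $0<\delta\leq\eta\leq\frac12$. There are $\gamma^+,\gamma^-\in\D_\delta$ such that the functions $F^\pm=(\gamma^\pm)^*f_\pm$ satisfy
\[
a(\gamma^\pm,f_\pm)\leq\frac1{96}+\eta\qquad\text{and}\qquad0\leq\hat F^\pm_0\leq\frac{\delta^2}\eta.
\]
\end{lem}

\begin{proof}
It suffices to construct $\gamma^+$. We can then take $\gamma^-(\theta)=-\gamma^+(-\theta)$, because $f_-(\theta)=f_+(-\theta)$ and \eqref{eq:W} is invariant under reflection.

Since $I=0$ for $f_+$, an admissible $F$ satisfies $W(F)\leq4\int_0^{2\pi}y'^2\,d\theta$, where $y=\sqrt F$. On $[-\delta,\delta]$, admissibility forces
\[
y(\theta)=\sqrt{\frac{2\delta}\pi}\,\cos\Big(\frac{\pi\theta}{4\delta}+\frac\pi4\Big),\qquad\text{so}\qquad\int_{-\delta}^\delta y'^2\,d\theta=\frac\pi8.
\]
We extend $y$ to $[\delta,2\pi-\delta]$, at first only as a piecewise linear function. Let $\ell=\delta/\eta\leq1$. Set $y=0$ on $[\delta,2\pi-\delta-\ell]$, and let $y$ increase linearly to $\sqrt{2\delta/\pi}$ on the remaining interval of length $\ell$. Then $y$ is continuous on the circle, and
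\[
\frac{4}{48\pi}\int_0^{2\pi}y'^2\,d\theta=\frac1{96}+\frac\eta{6\pi^2},\qquad\frac1{2\pi}\int_0^{2\pi}y^2\,d\theta\leq\frac{\delta(2\delta+\ell)}{\pi^2}\leq\frac{3\delta^2}{\pi^2\eta}.
\]
Both quantities are strictly smaller than the bounds we want.

Now approximate $y$ in $H^1([\delta,2\pi-\delta])$ by smooth functions that are positive in the interior and agree near the two endpoints with the square root prescribed by admissibility. This is possible because $y$ is nonnegative and has the correct endpoint values. Squaring, we obtain an admissible $F$ with
\[
\frac{W(F)}{48\pi}<\frac1{96}+\eta\qquad\text{and}\qquad\hat F_0<\frac{\delta^2}\eta.
\]
Apply Lemma~\ref{lem:prescribe}. The term $2I\tau(F)$ vanishes, so $\gamma^+=\gamma_j$ works for large $j$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
Since $\Lambda_\sigma\geq1$, we have $\delta_\sigma\leq\eta$. Applying Lemma~\ref{lem:parabolic} to each $\delta_\sigma$ gives $\gamma^\pm\in\D_\delta$. By \eqref{eq:transform}, \eqref{eq:mean}, and the bound $\delta_\sigma^2\Lambda_\sigma\leq\eta^2$,
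\begin{align*}
\langle\Psi_{\gamma^\pm},P_\pm\Psi_{\gamma^\pm}\rangle&=\sum_\sigma\Big(c_\sigma a(\gamma_\sigma^\pm,f_\pm)+\sum_iq_i\langle v_i,T_\sigma(F_\sigma^\pm)v_i\rangle\Big)\\
&\leq\sum_\sigma\Big(c_\sigma\Big(\frac1{96}+\eta\Big)+\frac{\delta_\sigma^2\Lambda_\sigma}\eta\Big)\leq\frac c{96}+(c+n)\eta.
\end{align*}

The flow of $f_+$ fixes $\pi/2$ and maps $J$ into itself for positive times. The flow of $f_-$ fixes $-\pi/2$ and maps $J$ into itself for negative times. Also $P_\pm\Omega=0$. By isotony, $P_+$ and $P_-$ both satisfy the hypotheses of Proposition~\ref{prop:kato} for $(\N,\Xi)$. By \eqref{eq:xi}, the vectors $\Psi_{\gamma^+}$ and $\Psi_{\gamma^-}$ have the same modulus $\xi$. Hence $\xi$ lies in the form domains of both operators, and
\[
\|P_+^{1/2}\xi\|^2+\|P_-^{1/2}\xi\|^2\leq4\Big(\frac c{96}+(c+n)\eta\Big).
\]

Since $f_++f_-=1$, the form sum of $P_+$ and $P_-$ is a self-adjoint operator that agrees with $H$ on $\HH^\infty\otimes\C^N\otimes\C^N$. This space is a core for $H$, so the form sum equals $H$. The left hand side above is therefore $\|H^{1/2}\xi\|^2$, and the theorem follows.
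\end{proof}

Together with Sections~\ref{sec:cardy} and \ref{sec:Linfty}, this completes the proof of Theorem~\ref{thm:main}.

\end{document}
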